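# Gromov–Witten invariants of varieties with a torus action: a closed formula beyond the toric and GKM cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a graph sum for the Gromov–Witten invariants, in all genera and with descendants, of a smooth projective variety with an arbitrary torus action. The integrals over moduli spaces of chains of orbits are evaluated in closed form from classical equivariant cohomology. When the fixed set is finite, the invariants are determined by equivariant K-theory and the tangent weights, and they satisfy the growth bound conjectured by Zinger. This applies to all Hilbert schemes of points on smooth projective toric surfaces.

## 1. Introduction

### Previous results

Spielberg [Sp], building on Kontsevich [Ko] and Graber–Pandharipande [GP], expressed the genus-zero primary invariants of a smooth projective toric variety as an explicit sum over graphs. Liu [Li] gave the formula in all genera with descendants. Liu and Sheshmani [LS] extended it to *GKM varieties*, those with finitely many fixed points and finitely many one-dimensional orbits. Holmes and Muratore [HM] showed that the answer then depends only on the GKM graph.

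When one-dimensional orbits move in families, an edge of a graph represents a moduli space of chains of orbits, which may be singular and obstructed. For $\mathbb C^*$-actions, Mustață and Mustață [MM] reduced the invariants to those of the fixed locus and to integrals over these spaces. They gave a procedure for the latter, whose input is the stacky variation of GIT of the variety and of its Białynicki-Birula strata.

Zinger [Z1, Conjecture 2.5] conjectured the following bound, for fixed genus and insertions from a fixed finite set:
$$|\langle\tau_{k_1}\gamma_1\cdots\tau_{k_n}\gamma_n\rangle_{g,\beta}|\le \frac{n!}{k_1!\cdots k_n!}\,C^{\,n+|\beta|}\qquad(n+|\beta|>0).\tag{Z}$$
Here $|\beta|$ is the degree. He proved it for projective spaces [Z2]. Recently Milanov [Mi] proved genus-zero convergence for GKM varieties, and Iritani [I2] proved (Z) for them without the factors $k_i!$. With [CI], this gives (Z) for GKM varieties in genus zero, and in all genera when the quantum cohomology is generically semisimple; see [I2, §1].

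### New results

Let a torus $T$ act on a smooth connected complex projective variety $X$.

* **Theorem A** (§2) extends Spielberg's formula to every such action, in all genera, with descendants and classes from $\overline M_{g,n}$. The edge terms are given in closed form by the classical equivariant cohomology of fixed loci of subgroups of $T$.
* **Theorem B** (§5). If $X^T$ is finite, all these invariants are explicitly determined by the tangent weights and the image of $K_T(X)\to K_T(X^T)$. For Hilbert schemes of points on toric surfaces, this computes them from partitions, in every genus and curve class.
* **Theorem C** (§6). If $X^T$ is finite, then (Z) holds in every genus. Neither the GKM condition nor semisimplicity is assumed.

Theorems B and C also cover all smooth projective spherical varieties and Bott–Samelson varieties. We do not treat orbifolds or non-algebraic symplectic manifolds.

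The main proof uses the Seidel space from the theory of shift operators [MO, I1]. Our factor $\Delta$ is the shift-operator factor for a fractional cocharacter. Characterizing a matrix by integrality and a degree bound is modelled on stable envelopes [MO]. Related cancellations of poles appear in [AO] and [Mi].

## 2. The formula

Cohomology has rational coefficients, and curve classes are taken modulo torsion. Let $M$ be the character lattice of $T$ and $K=\operatorname{Frac}H_T^*(\mathrm{pt})$. Let $F=X^T=\bigsqcup F_i$, with normal bundle $N$, and put $\mathsf H=H^*(F;K)$. We write $e(\cdot)$ for equivariant Euler classes. Fix an ample equivariant line bundle $L$, with weight $L_i$ on $F_i$, and set $|\beta|=L\cdot\beta$.

### 2.1 Edge terms

Fix $0\ne\chi\in M_{\mathbb Q}$. Let $T_\chi\subset T$ be the common kernel of the characters in $M\cap\mathbb Z\chi$; it may be disconnected. Put
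$$Y=X^{T_\chi},\qquad G=T/T_\chi\cong\mathbb C^*.$$
Then $Y$ is smooth and projective, and $Y^G=F$. The normal bundle of $F$ in $Y$ is the part of $N$ with weights in $\mathbb Z\chi$.

A class $\alpha\in H_G^*(Y)$ restricts to an element of $H^*(F)[\chi]$. Let $\alpha^\flat\in H^*(F)[u]$ be the result of replacing $\chi$ by $-u$ in it. Define
$$\Lambda=\text{the }K[[u]]\text{-span of all }\alpha^\flat\ \subset\ \mathsf H[[u]].$$

Choose a linear map $\ell:M_{\mathbb Q}\to\mathbb Q$ with $\ell(\chi)=1$, and put $z=\chi+u$. Write the equivariant Chern roots of $N$ as $w+\delta$, with $w\in M$ and $\delta$ non-equivariant. With $c$ running over integers, define
$$\Delta=\prod_{w+\delta}\ \frac{\prod_{0\le c<\ell(w)}(w+\delta-cz)}{\prod_{\ell(w)\le c<0}(w+\delta-cz)}\ \in\ \mathsf H((u)).\tag{1}$$

Number the $F_i$ so that $\ell(L_i)$ is non-increasing. Let $N^-\subset N$ be the part with weights in $\mathbb Z_{<0}\chi$. We use the following consequence of equivariant Morse theory [Ki]. Every $a\in H^*(F_i)$ has a *flow-up class* $\alpha(a)\in H_G^*(Y)$, which restricts to $a\,e(N^-)$ on $F_i$ and to zero on $F_j$ for $j<i$. Flow-up classes of a basis form a $\mathbb Q[\chi]$-basis of $H_G^*(Y)$.

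Choose them linearly and homogeneously in $a$. Put
$$A(a)=\alpha(a)^\flat,\qquad \varepsilon=e(N^-)|_{\chi\mapsto-u},\qquad U=\Delta\circ A\circ(\Delta\varepsilon)^{-1}.$$
Write $[\ ]_-$ and $[\ ]_+$ for the polar and regular parts at $u=0$.

**Lemma 1.** *There is a unique $S_\chi(u)\in1+u^{-1}\operatorname{End}(\mathsf H)[u^{-1}]$ with $S_\chi(u)\mathsf H\subset\Delta\Lambda$. It is unitriangular, and its inverse is the finite sum*
$$S_\chi^{-1}=\sum_{r\ge0}(-1)^rU_r,\qquad U_0=1,\quad U_{r+1}=[U_r(U-1)]_-.\tag{2}$$

*Proof.* The only factors in (1) that are not invertible over $K[[u]]$ are the denominators with $w=c\chi$. Their product is $\varepsilon$, so $\Delta\varepsilon$ is a unit of $\mathsf H[[u]]$. Hence $U\mathsf H[[u]]=\Delta\Lambda$, and $U$ is block unitriangular with respect to the $F_i$.

The map $v\mapsto[Uv]_+$ on $\mathsf H[[u]]$ is unipotent, hence bijective. So each $a\in\mathsf H$ is the regular part of exactly one element of $\Delta\Lambda$. This gives existence and uniqueness, and shows that $S_\chi=UB$ with $B$ regular and unitriangular.

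Now $S_\chi^{-1}U=B^{-1}$ is regular and $S_\chi^{-1}-1$ is polar. Therefore $S_\chi^{-1}=1-[S_\chi^{-1}(U-1)]_-$, and iteration gives (2). ∎

Define the *edge kernel* $E_\chi(x,y)\in H^*(F\times F;K)[x^{-1},y^{-1}]$ by
$$e(N)\,\mathrm{pr}_{2*}\big(\mathrm{pr}_1^*a\cdot E_\chi(x,y)\big)=\frac{S_\chi(y)\,S_\chi(-x)^{-1}-1}{x+y}\,a\qquad(a\in\mathsf H).\tag{3}$$
The division is exact because the numerator vanishes at $y=-x$.

### 2.2 Graphs and vertex terms

A *graph of type $(g,n,\beta)$* is a connected graph $\Gamma$ with $n$ numbered legs and the following labels.

* Each vertex $v$ has a component $F_v$ of $F$, a genus $g_v$, and an effective class $\beta_v$ on $F_v$, possibly zero.
* Each flag (half of an edge) $h$ has a weight $0\neq\chi_h\in M_{\mathbb Q}$. The two flags of an edge have opposite weights.
* Each edge $\{h,h'\}$ from $v$ to $v'$ has a curve class $\beta_{hh'}$ of positive degree. It must satisfy, and is determined by,
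$$\eta|_p-\eta|_{p'}=\langle\eta,\beta_{hh'}\rangle\,\chi_h\qquad(\eta\in H_T^2(X),\ p\in F_v,\ p'\in F_{v'}).\tag{4}$$

We require that $\sum g_v+b_1(\Gamma)=g$ and that the classes sum to $\beta$.

Let $m_v$ be the number of flags and legs at $v$. Call $v$ *unstable* if $g_v=0$, $\beta_v=0$ and $m_v\le2$. We forbid unstable vertices carrying two flags of opposite weights. There are finitely many graphs of each type.

Give each flag a variable $x_h$ and put $\omega_h=\chi_h-x_h$. For stable $v$, let $M_v=\overline M_{g_v,m_v}(F_v,\beta_v)$ with its virtual class, universal curve $\pi$ and universal map $f$. Put
$$V_v=\frac1{e(R\pi_*f^*N)}\prod_{h\text{ at }v}\frac{\mathrm{ev}_h^*e(N)}{\omega_h-\psi_h}.$$
For unstable $v$, let $M_v=F_v$, with all evaluation maps equal to the identity. Put:

* $V_v=\omega_h$ for one flag and no leg;
* $V_v=1$ and $\psi_i=-\omega_h$ for one flag and the leg $i$;
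* $V_v=e(N)/(\omega_h+\omega_{h'})$ for two flags.

These terms are expanded as power series in the $x_h$.

**Theorem A.** *Let $\beta\ne0$ or $2g-2+n>0$. Let $\gamma_i\in H_T^*(X)$ and $\zeta\in H^*(\overline M_{g,n})$, and put $I=\mathrm{st}^*\zeta\prod_i\mathrm{ev}_i^*\gamma_i\,\psi_i^{k_i}$. Then*
$$\int_{[\overline M_{g,n}(X,\beta)]^{\rm vir}}I=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\operatorname*{Res}_{x=0}\int_{\prod_v[M_v]}I\ \prod_vV_v\prod_{\{h,h'\}}(\mathrm{ev}_h,\mathrm{ev}_{h'})^*E_{\chi_h}(x_h,x_{h'}).\tag{5}$$

The residue is the coefficient of $\prod_hx_h^{-1}$. On the right, $\mathrm{st}$ glues the vertex curves along $\Gamma$ and stabilizes. The class $\zeta$ is omitted if $2g-2+n\le0$.

If $F$ is finite, the integrals on the right are Hodge integrals. In general they are twisted invariants of $F$, as in [CG].

## 3. Reduction to chains

This section is standard; compare [GP] and [MM, §2]. We use two localization results.

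1. Let a torus $\widehat T\supset T$ act on a proper Deligne–Mumford stack $Z$. Then $H_*^{\widehat T}(Z^T)\to H_*^{\widehat T}(Z)$ becomes an isomorphism after inverting the characters that are nontrivial on $T$. This is the classical localization theorem, applied to the coarse space.
2. For a stack $Z$ of stable maps, the class on $Z^T$ corresponding to $[Z]^{\rm vir}\in H_*^T(Z)\otimes K$ is $[Z^T]^{\rm vir}/e(N^{\rm vir})$ [GP]. We call it the *localized class*.

We freely replace $T$ by a finite cover. Then $T$ acts on the domain of a fixed stable map, making the map equivariant. Each component either maps to $F$, with trivial action, or is *moving*. A moving component is a $\mathbb P^1$ with nonzero opposite tangent weights at its two fixed points, and it has no other special points.

A *$\chi$-chain* is a fixed two-pointed stable map whose domain is a chain of moving components, with the markings at its two ends. Each component must have tangent weight $\chi$ at the fixed point nearer the first marking.

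Let $M_\chi$ be the stack of $\chi$-chains and $\mu_\chi$ its localized class. The class of a chain satisfies (4), by localization on each component. Put $\bar\psi_1=\psi_1+\chi$ and $\bar\psi_2=\psi_2-\chi$. These are the non-equivariant cotangent classes on $M_\chi$. Define
$$E_\chi^{\rm geo}(x,y)=(\mathrm{ev}_1,\mathrm{ev}_2)_*\frac{\mu_\chi}{(x-\bar\psi_1)(y-\bar\psi_2)}.$$

**Proposition 2.** *$M_\chi$ is open and closed in the fixed locus, and (5) holds with $E^{\rm geo}$ in place of $E$.*

*Proof.* Cut a fixed stable map at every node whose smoothing line has nonzero weight. An uncut node joins either two components mapping to $F$, or two moving components with opposite weights there. Nodes of the second kind cannot form a cycle, since $\ell(L_i)$ strictly decreases along a $\chi$-chain. So the pieces are stable maps to $F$ and chains, and they define a graph $\Gamma$.

Cut nodes persist under fixed deformations, and weights are locally constant. Thus $\Gamma$ is locally constant on the fixed locus. Its locus is the quotient by $\mathrm{Aut}\,\Gamma$ of the fibre product, over copies of $F$, of the $M_v$ and the $M_{\chi_h}$.

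Apply the normalization sequence at the cut nodes to $f^*T_X$. Each node contributes $T_X|_F=T_F\oplus N$. The fixed part $T_F$ identifies the virtual class with the Gysin pullback of the product of virtual classes along the diagonal of $F$. The moving part contributes $e(N)$.

Smoothing a cut node contributes the inverse of the sum of its two tangent classes. An unmarked free end contributes its tangent class, through the infinitesimal automorphism moving it. The tangent class at the end $h$ of a chain is $\chi_h-\bar\psi_h$. These are exactly the factors of §2.2 with $x_h=\bar\psi_h$.

Finally use $\operatorname{Res}_{x=0}\varphi(x)/(x-\bar\psi)=\varphi(\bar\psi)$ and push forward from each $M_{\chi_h}$. ∎

## 4. Evaluation of the chain integrals

Fix $\chi$ and define
$$S^{\rm geo}(u)\,a=a+e(N)\,\mathrm{ev}_{2*}\frac{\mathrm{ev}_1^*a\cap\mu_\chi}{u-\bar\psi_2}.$$
This operator lies in $1+u^{-1}\operatorname{End}(\mathsf H)[u^{-1}]$. The following is the main step.

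**Proposition 3.** $S^{\rm geo}=S_\chi$.

*Proof.* By Lemma 1 it suffices to show that $S^{\rm geo}a\in\Delta\Lambda$ for $a\in H^*(F)$. Pass to a cover of $T$ on which $\chi$ is a character. This does not change $Y$, $\Lambda$ or $\Delta$. Now $T_\chi=\ker\chi$, and $\chi$ identifies $G$ with $\mathbb C^*$. Write $t\cdot y$ for the action of this $\mathbb C^*$ on $Y$, and let $\nu=N_{Y/X}$.

*Step 1: chains lie in $Y$.* The diagonalizable group $T_\chi$ acts trivially on the domain of each $\chi$-chain, hence on every flat family of them. So $X$ and $Y$ have the same stack of $\chi$-chains.

We have $T_X|_Y=T_Y\oplus\nu$, and $\nu$ has no $T_\chi$-invariants. Thus $R\pi_*f^*\nu$ has no $T$-fixed part, and
$$\mu_\chi=\mu_\chi^Y/e(R\pi_*f^*\nu).\tag{6}$$

*Step 2: the Seidel space.* Glue two copies of $Y\times\mathbb A^1$, with coordinates $(y,t)$ and $(y',t')$, by $t'=t^{-1}$ and $y=t\cdot y'$. This gives a smooth projective $Y$-bundle $P\to\mathbb P^1$.

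Let $\widehat T=T\times\mathbb C^*$, and let $u$ be the standard character of the second factor. It acts on $P$ by
$$(g,s)(y,t)=(gy,\ \chi(g)st),\qquad (g,s)(y',t')=(s^{-1}\cdot y',\ \chi(g)^{-1}s^{-1}t').$$
The tangent weight of the base at $0$ is $z$. On the fibre $P_\infty\cong Y$, the torus $T$ acts trivially and a $G$-weight $k\chi$ becomes $-ku$. Consequently
$$\text{the image of }H_{\widehat T}^*(P_\infty)\otimes K[[u]]\to\mathsf H[[u]]\text{ is }\Lambda.\tag{7}$$
Here and below, tensor products are over $H^*_{\widehat T}(\mathrm{pt})$.

Next we extend $\nu$ to $P$. Each nontrivial character of $T_\chi$ has a unique lift $\rho\in M$ with $0<\ell(\rho)\le1$. Write $\nu=\bigoplus_\rho\nu_\rho\otimes\mathbb C_\rho$, where each $\nu_\rho$ is $G$-equivariant. Apply the gluing above to each $\nu_\rho$, tensor with $\mathbb C_\rho$, and sum. The result is a $\widehat T$-bundle $\mathcal N$ on $P$. It has no $T_\chi$-invariants, and $\mathcal N|_{P_0}=\nu$.

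Along $F\times\mathbb P^1\subset P$, the weight-$w$ summand $N_w$ of $N$ extends to $N_w\boxtimes\mathcal O(k)$. There are two cases.

* If $w\notin\mathbb Z\chi$, it is a summand of $\mathcal N$, and $k=\lceil\ell(w)\rceil-1$.
* If $w\in\mathbb Z\chi$, it is a summand of the normal bundle $N'$ of $F\times\mathbb P^1$, and $k=\ell(w)$.

A Chern root $w+\delta$ contributes
$$\frac{\prod_{0\le c\le k}(w+\delta-cz)}{\prod_{k<c<0}(w+\delta-cz)}$$
to the Euler class of $R\Gamma(\mathbb P^1,\cdot)$. In the first case this is its factor in (1). In the second it is that factor times $w+\delta-kz=\delta-ku$. Therefore
$$e\big(R\Gamma(\mathbb P^1,N'\oplus\mathcal N)\big)=\Delta\,e_\infty,\qquad e_\infty:=e(N_{F/P_\infty}).\tag{8}$$

*Step 3: a class with no pole at $u=0$.* Let $W$ be the stack of $\chi$-chains in $P$, for the action of $T$, that have degree one over $\mathbb P^1$. It is proper, $\widehat T$-invariant, and open and closed in the $T$-fixed locus of a finite union $Z$ of spaces $\overline M_{0,2}(P,\cdot)$.

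There are no moving components in $P_\infty$. So a point of $W$ is a possibly empty $\chi$-chain in $P_0$, followed by a section $y'=\text{const}$. The evaluation maps are $\mathrm{ev}_1:W\to F\subset P_0$ and $\mathrm{ev}_2:W\to P_\infty$.

Characters of $\widehat T$ that are nontrivial on $T$ are units of $K[[u]]$. By the localization theorem, $[Z]^{\rm vir}$ has a well-defined component
$$\xi\in H_*^{\widehat T}(W)\otimes K[[u]].$$

On $W$, resolve $R\pi_*f^*\mathcal N$ by equivariant vector bundles and decompose by $T$-weight. The weight-zero part is acyclic, because $T_\chi$ acts trivially on the curves and without invariants on $\mathcal N$. A rank-$r$ bundle of $T$-weight $w\ne0$ has Euler class $w^r$ modulo $u$ and nilpotents. This class is therefore a unit in the finite $K[[u]]$-algebra $H_{\widehat T}^*(W)\otimes K[[u]]$. Hence
$$\Phi=\mathrm{ev}_{2*}\frac{\mathrm{ev}_1^*a\cap\xi}{e(R\pi_*f^*\mathcal N)}\ \in\ H_{\widehat T}^*(P_\infty)\otimes K[[u]]$$
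is defined without inverting $u$. By (7), $\Phi|_F\in\Lambda$.

*Step 4: computing $\Phi$.* Invert $u$. By uniqueness in the localization theorem, $\xi$ is the sum of the localized classes of the $\widehat T$-fixed loci in $W$. A point of $W$ is $\widehat T$-fixed exactly when $y'\in F$. So these loci are $F$ (a section alone) and $M_\chi$ (a chain followed by a section).

For a section alone, $H^0(T_{\mathbb P^1})$ has weights $z,0,-z$, and the zero weight cancels the automorphism of the pointed domain. By (8), the contribution including the twist by $\mathcal N$ is
$$\frac{[F]}{-z^2\Delta e_\infty}.$$

For a chain followed by a section, use the normalization sequence as in Proposition 2. The section factor $1/(-z^2\Delta e_\infty)$, pulled back from the node, is multiplied by three terms.

* The chain gives $\mu_\chi/z$, by (6) and because the normal bundle of $P_0$ is trivial of weight $z$.
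* The node gives $z\,e(N_{F/Y})\,e(\nu|_F)=z\,e(N)$.
* Smoothing the node gives $1/(z-\psi_2)=1/(u-\bar\psi_2)$, where $\psi_2$ refers to the end of the chain in $P_0$.

Adding the two loci gives
$$\Phi=\iota_*\frac{S^{\rm geo}(u)a}{-z^2\Delta e_\infty},\qquad \iota:F\hookrightarrow P_\infty.$$
Since $\iota^*\iota_*$ is multiplication by $e_\infty$, we get $S^{\rm geo}a=-z^2\Delta\,\Phi|_F\in\Delta\Lambda$. ∎

**Proposition 4.** $E_\chi^{\rm geo}=E_\chi$.

*Proof.* We use an equivariant form of a relation of Lee and Pandharipande [LP]. On a smooth two-pointed rational curve, $dt|_0\otimes d(t^{-1})|_\infty$ canonically trivializes the product of the two cotangent lines. Near a node $t_1t_2=\epsilon$ separating the markings, this section equals $\epsilon\,d(t_1^{-1})\otimes d(t_2^{-1})$. Across a node that does not separate them, it stays nonzero. So on the smooth stack of prestable curves, $\psi_1+\psi_2$ is the divisor of nodes separating the markings.

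The splitting axiom [Be] now gives, equivariantly,
$$(\psi_1+\psi_2)\cap[\overline M_{0,2}(X,\beta)]^{\rm vir}=\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1,\beta_2\ne0}}\mathrm{gl}_*\,\mathrm{diag}_X^!\big([\overline M_{0,2}(X,\beta_1)]^{\rm vir}\times[\overline M_{0,2}(X,\beta_2)]^{\rm vir}\big).$$
Take the localized component on $M_\chi$. Its preimage under gluing is $M_\chi\times_FM_\chi$, and $\psi_1+\psi_2=\bar\psi_1+\bar\psi_2$. By excess intersection,
$$(\bar\psi_1+\bar\psi_2)\cap\mu_\chi=\mathrm{gl}_*\big(e(N)\cap\mathrm{diag}_F^!(\mu_\chi\times\mu_\chi)\big).$$

Define $S'$ like $S^{\rm geo}$, with $\bar\psi_1$ in place of $\bar\psi_2$. Let $\mathcal E$ be the operator attached to $E^{\rm geo}_\chi$ by the left side of (3). The identity
$$\frac{x+y}{(x-\bar\psi_1)(y-\bar\psi_2)}=\frac1{y-\bar\psi_2}+\frac1{x-\bar\psi_1}+\frac{\bar\psi_1+\bar\psi_2}{(x-\bar\psi_1)(y-\bar\psi_2)}$$
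gives
$$(x+y)\mathcal E=(S^{\rm geo}(y)-1)+(S'(x)-1)+(S^{\rm geo}(y)-1)(S'(x)-1)=S^{\rm geo}(y)S'(x)-1.$$
Setting $y=-x$ shows that $S'(x)=S^{\rm geo}(-x)^{-1}$. Now apply Proposition 3. ∎

Propositions 2 and 4 prove Theorem A. They also show that $E_\chi$ does not depend on $\ell$.

## 5. Finite fixed sets

From now on $F$ is finite. The flow-up class $\alpha_p$ of a point is homogeneous, so $\kappa_{qp}=\alpha_p|_q/\alpha_p|_p$ is a rational number. Thus
$$U_{qp}=\kappa_{qp}\,\Delta_q/\Delta_p.\tag{9}$$

**The toric case.** The components of $Y$ are points and lines. Consider a line from $p$ to $q$ with weight $d\chi$ at $p$, where $d>0$. Then $\kappa_{qp}=1$, and $(S_\chi)_{qp}=[\Delta_q/\Delta_p]_-$ has a simple pole. Formula (3) gives
$$E_\chi|_{(p,q)}=\frac1{xy}\cdot\frac1d\cdot\frac{(-1)^d}{d!^2\chi^{2d}}\prod\frac{\prod_{m<c<0}(w-c\chi)}{\prod_{0\le c\le m}(w-c\chi)}.$$
The product runs over the summands $\mathcal O(m)$, of weight $w$ at $p$, of the normal bundle pulled back to the $d$-fold cover. This recovers Spielberg's edge factor, including the automorphism factor $1/d$.

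**A non-GKM example.** Let $\mathbb C^*$ act on $\mathbb P^2$ with weights $0,1,2$. Set the equivariant parameter to $1$ and take $\chi=1$. Then
$$\Delta=\Big(2(1-u),\ \frac1u,\ \frac1{2u^2(u-1)}\Big),\qquad \kappa_{10}=\kappa_{20}=1,\quad\kappa_{21}=2.$$
Hence $S_{10}=1/(2u)$, $S_{21}=-1/u$ and $S_{20}=-1/(4u^2)$, and
$$E_\chi|_{(0,2)}=-\frac{x+y}{8x^2y^2}.$$
As a check, the chains form the pencil of conics spanned by $X_0X_2$ and $X_1^2$. On it $\int\bar\psi_1=1/2$, and the normal weights are $\pm1,\pm1,\pm2$. This gives $\int\bar\psi_1\mu_\chi=-1/8$ directly.

**Theorem B.** *Let $F$ be finite. Choose $\ell$ so that $\ell(w)\notin\mathbb Z$ for all tangent weights $w\notin\mathbb Z\chi$. For $V\in K_T(X)$ with $V_p=\sum_wm_{p,w}\mathbb C_w$, put*
$$\mathrm{ch}_\chi(V)=\Big(\sum_wm_{p,w}\exp\big((2\pi i-u)\ell(w)\big)\Big)_{p\in F}.$$
*These vectors span $\Lambda$ after extending scalars from $\mathbb Q$ to $\mathbb C$. Consequently the tangent representations and the image of $K_T(X)_{\mathbb Q}\to K_T(F)_{\mathbb Q}$ determine all the integrals (5).*

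*Proof.* Such an $\ell$ exists. Indeed, the condition is automatic for $w\in\mathbb Q\chi$, and otherwise $\ell(w)$ is a nonconstant affine function of $\ell$.

Let $\Lambda_{\mathbb C}$ be the $\mathbb C[[u]]$-span of the $\alpha_p^\flat$. Write $V|_Y=\sum_\rho V_\rho\otimes\mathbb C_\rho$ with $V_\rho\in K_G(Y)$. Since $\ell$ is integral on the weights of $G$,
$$\mathrm{ch}_\chi(V)=\sum_\rho\exp\big((2\pi i-u)\ell(\rho)\big)\,\mathrm{ch}_G(V_\rho)^\flat\in\Lambda_{\mathbb C}.$$

Take a generic cocharacter $\sigma$ with $\langle\chi,\sigma\rangle>0$. Let $Z_p\subset X$ be the closure of the Białynicki-Birula cell of $p$. The matrix with columns $\mathrm{ch}_\chi(\mathcal O_{Z_p})$ is triangular in a suitable order. Its diagonal entries are
$$\prod_{w\in T_pX,\ \langle w,\sigma\rangle<0}\Big(1-\exp\big(-(2\pi i-u)\ell(w)\big)\Big).$$
By the choice of $\ell$, this entry vanishes at $u=0$ to order exactly $\operatorname{rk}N_p^-$. So the determinant has the same order as $\det A$, and these columns span $\Lambda_{\mathbb C}$.

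The given data therefore determine $\Lambda$ and $\Delta$, hence $S_\chi$ by Lemma 1. They also determine $H_T^*(X)\subset H_T^*(F)$, which is spanned by components of Chern characters. This fixes the insertions and the classes (4). The vertex terms depend only on tangent weights. ∎

The classes of the fixed points show that $\Lambda\supset u^{\dim X}\mathsf H[[u]]$. So $S_\chi$ is obtained from any finite spanning set of $\Lambda$ by finite linear algebra.

### Hilbert schemes

Let $\Sigma$ be a smooth projective toric surface and $X=\mathrm{Hilb}^m(\Sigma)$. The fixed points are the tuples of partitions $(\lambda_s)_{s\in\Sigma^T}$ of total size $m$. The tangent weights are given by the usual arm–leg formula, and the action is not GKM for $m\ge2$.

Let $t_{s,1},t_{s,2}$ be the tangent characters at $s$. For an equivariant line bundle $V$ on $\Sigma$, the tautological bundle $V^{[m]}$ has fibre
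$$\sum_sV_s\sum_{(i,j)\in\lambda_s}t_{s,1}^{-i}t_{s,2}^{-j},\tag{10}$$
with boxes numbered from $(0,0)$.

**Corollary 5.** *The classes $V^{[m]}$, their duals and their Adams operations generate $K_T(X)_{\mathbb Q}$ as a $K_T(\mathrm{pt})_{\mathbb Q}$-algebra. Hence (10) and Theorems A and B compute every Gromov–Witten invariant of $\mathrm{Hilb}^m(\Sigma)$ from partitions and Hodge integrals.*

*Proof.* We use the diagonal argument of Ellingsrud and Strømme [ES]. Let $\mathcal T$ be the subalgebra generated. It is closed under exterior powers and duals.

For ideals $I,J$ of colength $m$ we have $\mathrm{Ext}^2(I,J)=0$, since $H^0(K_\Sigma)=0$. Also $\mathrm{Hom}(I,J)$ is $\mathbb C$ if $I=J$ and zero otherwise. So $\mathcal R=R\mathrm{Hom}(I,J)$ on $X\times X$ is represented by equivariant bundles $B_0\to B_1$, with $\operatorname{rk}B_1-\operatorname{rk}B_0=2m-1$.

The induced section of $B_1(1)$ on $\mathbb P(B_0)$ cuts out the scheme of fibrewise nonzero maps $I\to J$ up to scale. This scheme maps isomorphically to the diagonal, so it has the expected codimension. Pushing forward the Koszul complex gives
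$$[\mathcal O_{\rm diag}]=1-\det\mathcal R\cdot\textstyle\bigwedge^{2m-1}(-\mathcal R).$$

The module $K_T(\Sigma)$ is free, is spanned by line bundles, has a perfect Euler pairing, and satisfies the Künneth formula. Hence the Künneth components of the universal ideal are $K_T(\mathrm{pt})$-combinations of $1$ and the $V^{[m]}$. So $\mathcal R$ is an integral combination of external products of bundles with classes in $\mathcal T$, and $[\mathcal O_{\rm diag}]\in\mathcal T\boxtimes\mathcal T$. Every class $b$ equals $\mathrm{pr}_{2*}([\mathcal O_{\rm diag}]\,\mathrm{pr}_1^*b)$, which lies in $\mathcal T$. ∎

## 6. Zinger's bound

**Theorem C.** *Suppose $X$ has a torus action with finite fixed set. For every $g$ and every finite set of classes in $H^*(X)$, there is a constant $C$ for which (Z) holds. In particular, the primary potential in each genus and the big quantum product converge near the large-radius limit.*

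Bounding a localization sum term by term is the strategy of [Z2, I2]. The new inputs are the edge estimate and the treatment of ancestor classes.

*Proof.* Replace $T$ by a subgroup $\mathbb C^*$ with the same fixed points; Theorem A still applies. Take insertions from a homogeneous basis of $H^*(X)$, lift them homogeneously, and set the equivariant parameter to $1$. This does not change an integral whose degree equals the virtual dimension, and all other non-equivariant invariants vanish.

Let $B\ge1$ bound the absolute values of all tangent weights and all $L_p-L_q$. Below, $C$ denotes varying constants depending only on $g$, $X$ and these choices.

*Step 1: edges.* An edge of degree $d$ from $p$ to $q$ has $\chi=(L_p-L_q)/d$. Thus $\chi\in\frac1d\mathbb Z$ and $1/d\le|\chi|\le B$. We claim that $E_\chi$ has bounded degree in $x^{-1},y^{-1}$, with coefficients at most $C^d$.

In a factor $w-c\chi-cu$ of (1), the integer $c$ lies between $0$ and $w/\chi$, so $|c|\le Bd$. For fixed $w$, the nonzero numbers $|w-c\chi|$ are distinct multiples of $1/d$, each at most $B$. If there are $k\le Bd$ of them, their product lies between $k!/d^k\ge\exp(-d)$ and $B^k$.

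Let $r=1/(2Bd^2)$. For $|u|\le r$ we have $|cu|\le1/(2d)$, so each such factor changes in modulus by a ratio between $1/2$ and $2$. A factor with $w=c\chi$ has modulus between $r$ and $1$ on $|u|=r$. Hence $\Delta_p^{\pm1}$ is holomorphic on $0<|u|\le r$, has a pole of order at most $\dim X$, and is bounded by $C^d$ on $|u|=r$.

Only finitely many subvarieties $Y$ occur, so the $\kappa_{qp}$ in (9) can be taken from a finite set. By Cauchy's estimate, taking a polar part multiplies the maximum on the circle by at most the pole order. Formula (2) involves a bounded number of operations, and so does inverting a unitriangular matrix. Thus $S_\chi^{\pm1}$ has bounded pole order and coefficients at most $C^d$. The claim follows from (3).

*Step 2: Hodge integrals.* Let $g'\le g$, and let $\lambda$ be a product of at most $\dim X$ Chern classes of the Hodge bundle. Then
$$0\le\int_{\overline M_{g',m}}\lambda\prod\psi_i^{a_i}\le\frac{C^{m+1}\,m!}{\prod a_i!}.\tag{11}$$
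To see the upper bound, let $b_m$ be the largest absolute value of $\prod a_i!$ times the integral. For $m>3g+3$, a nonzero integral has some $a_i\le1$. The string or dilaton equation then gives $b_m\le2m\,b_{m-1}$.

The Hodge bundle and the $\psi_i$ are nef [Kol]. Monomials in the Chern classes of a nef bundle, multiplied by nef divisors, are nonnegative on effective cycles [DPS]. This gives the lower bound.

For a forgetful map $\varpi$, the class $\varpi^*\psi_i$ is nef and $\psi_i-\varpi^*\psi_i$ is effective. Replacing one factor at a time shows that (11) remains true when some of the factors $\psi_i$ are replaced by $\varpi^*\psi_i$.

*Step 3: ancestors.* Let $2g-2+n>0$ and $\tilde\psi_i=\mathrm{st}^*\psi_i$. We claim that
$$\sum_{|\beta|=d}\Big|\int_{[\overline M_{g,n}(X,\beta)]^{\rm vir}}\prod\tilde\psi_i^{k_i}\mathrm{ev}_i^*\gamma_i\Big|\le\frac{C^{n+d+1}\,n!}{\prod k_i!}.\tag{12}$$

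Apply (5). For a given graph, stabilization carries each leg $i$ to a flag or leg $h(i)$ at a stable vertex, and $i\mapsto h(i)$ is injective. The class $\tilde\psi_i$ becomes $\varpi^*\psi_{h(i)}$ for a forgetful map $\varpi$ at that vertex.

Let $d_h$ be the degree of the edge containing $h$. For $|x_h|\le1/(2d_h)$ we have $|\omega_h|^{-1}\le2d_h$. Expand each $1/(\omega_h-\psi_h)$, and use Step 2 together with $(a+k)!\ge a!\,k!$. The integral at a stable vertex $v$ is then at most
$$\frac{C^{m_v+1}m_v!}{\prod_{h(i)\text{ at }v}k_i!}\ \prod_{h\text{ at }v}\ \sum_{a\ge0}\frac{(2d_h)^{a+1}}{a!}\ \le\ \frac{C^{m_v+1+\sum d_h}\,m_v!}{\prod_{h(i)\text{ at }v}k_i!}.$$
By Cauchy's estimate, a bound of the same form holds for its Taylor coefficients of bounded order in each $x_h$. It also holds at unstable vertices, since $|\chi_h|\le B$ and a nonzero $\chi_h+\chi_{h'}$ has modulus at least $1/(d_hd_{h'})$.

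Suppose $\Gamma$ has $b$ edges and $s$ vertices. Then $b\le d$ and $b+1-g\le s\le b+1$. By Step 1, $\Gamma$ contributes at most
$$\frac{C^{n+d+1}}{\prod k_i!}\cdot\frac{\prod m_v!}{|\mathrm{Aut}\,\Gamma|}.$$

An underlying graph has at most $C^{d+1}$ labellings, since the endpoints and degree of an edge determine its weights. To sum over underlying graphs, number the vertices and edges, orient the edges, and distribute the $2b+n$ flags and legs into $s$ ordered lists. This gives
$$\sum\frac{\prod m_v!}{|\mathrm{Aut}|}\le\frac{(2b+n)!}{s!\,b!\,2^b}\binom{2b+n+s-1}{s-1}\le C^{n+b+1}\,n!.$$
Here we used $(2b+n)!\le3^{2b+n}b!^2\,n!$ and $b!/s!\le(b+1)^g$. Summing over $b$ and $s$ proves (12).

*Step 4: descendants.* For $j,d\ge1$, define operators $R_{j,d}$ on $H^*(X)$ by
$$(R_{j,d}\gamma,\gamma')=\sum_{|\beta|=d}\langle\tau_{j-1}\gamma,\gamma'\rangle_{0,\beta}.$$
Put $R_{0,0}=1$, and $R_{j,d}=0$ when exactly one index is zero.

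Let $D=c_1(L)$, and let $Q_d$ be the degree-$d$ part of small quantum multiplication by $D$. By (12), $\|Q_d\|\le C^d$ for $d\ge1$. The divisor equation and the topological recursion relation give
$$d\,R_{j+1,d}=[D,R_{j,d}]+\sum_{d'=1}^dQ_{d'}R_{j,d-d'}.$$

Iterating expresses $R_{j,d}$ as a sum over at most $2^{j+d}$ sequences $1\le d_1\le\dots\le d_j=d$. Each term has norm at most $C^{j+d}/(d_1\cdots d_j)$. A repetition $d_{i+1}=d_i$ applies $\mathrm{ad}\,D$, and $(\mathrm{ad}\,D)^{2\dim X+1}=0$. So nonzero terms have $d_i\ge i/(2\dim X+1)$, and
$$\|R_{j,d}\|\le C^{j+d}/j!.\tag{13}$$

For $2g-2+n>0$, the Kontsevich–Manin relation [KM] computes descendant invariants by replacing each $\psi_i^k\,\mathrm{ev}_i^*\gamma$ with $\sum_{j\le k}\sum_{d'}\tilde\psi_i^{k-j}\mathrm{ev}_i^*R_{j,d'}\gamma$. The degrees $d'$ are subtracted from the total degree $d$. This produces at most $2^{\sum k_i+n+d}$ terms, and $k!\le2^kj!\,(k-j)!$.

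For a nonzero invariant, $\sum k_i$ is at most the virtual dimension, which is at most $C(n+d+1)$. So (12) and (13) give (Z).

The cases $2g-2+n\le0$ have $\beta\neq0$ and reduce to those already treated. For $n=0$, use the divisor equation. In genus zero the string equation gives
$$\langle\tau_a\gamma\rangle=\langle\tau_{a+2}\gamma,1,1\rangle,\qquad\langle\tau_a\gamma,\tau_b\gamma'\rangle=\sum_{j=0}^b(-1)^j\langle\tau_{a+1+j}\gamma,\tau_{b-j}\gamma',1\rangle.$$
The bound follows since $a!\,b!\le2^{a+b+1}(a+1+j)!\,(b-j)!$. ∎

## References

[AO] M. Aganagic, A. Okounkov, *Elliptic stable envelopes*, J. Amer. Math. Soc. 34 (2021).

[Be] K. Behrend, *Gromov–Witten invariants in algebraic geometry*, Invent. Math. 127 (1997).

[CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[CI] T. Coates, H. Iritani, *On the convergence of Gromov–Witten potentials and Givental's formula*, Michigan Math. J. 64 (2015).

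[DPS] J.-P. Demailly, T. Peternell, M. Schneider, *Compact complex manifolds with numerically effective tangent bundles*, J. Algebraic Geom. 3 (1994).

[ES] G. Ellingsrud, S. A. Strømme, *Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$*, J. Reine Angew. Math. 441 (1993).

[GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[HM] D. Holmes, G. Muratore, *Computations in equivariant Gromov–Witten theory of GKM spaces*, arXiv:2509.07562.

[I1] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017).

[I2] H. Iritani, *Convergence of Gromov–Witten potentials by localization*, arXiv:2611.41362.

[Ki] F. Kirwan, *Cohomology of quotients in symplectic and algebraic geometry*, Princeton University Press, 1984.

[KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).

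[Ko] M. Kontsevich, *Enumeration of rational curves via torus actions*, in The moduli space of curves, Birkhäuser, 1995.

[Kol] J. Kollár, *Projectivity of complete moduli*, J. Differential Geom. 32 (1990).

[Li] C.-C. M. Liu, *Localization in Gromov–Witten theory and orbifold Gromov–Witten theory*, in Handbook of Moduli II, 2013.

[LP] Y.-P. Lee, R. Pandharipande, *A reconstruction theorem in quantum cohomology and quantum K-theory*, Amer. J. Math. 126 (2004).

[LS] C.-C. M. Liu, A. Sheshmani, *Equivariant Gromov–Witten invariants of algebraic GKM manifolds*, SIGMA 13 (2017).

[Mi] T. Milanov, *Convergence of the big J-function of a GKM manifold*, arXiv:2611.23650.

[MM] A. Mustață, A. Mustață, *Gromov–Witten invariants for varieties with $\mathbb C^*$ action*, arXiv:1505.01471.

[MO] D. Maulik, A. Okounkov, *Quantum groups and quantum cohomology*, Astérisque 408 (2019).

[Sp] H. Spielberg, *The Gromov–Witten invariants of symplectic toric manifolds*, arXiv:math/0006156.

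[Z1] A. Zinger, *Some conjectures on the asymptotic behavior of Gromov–Witten invariants*, arXiv:1610.02971.

[Z2] A. Zinger, *Energy bounds and vanishing results for the Gromov–Witten invariants of the projective space*, arXiv:1801.07242.
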